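# Geometrically infinite complex hyperbolic disc bundles over surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct discrete subgroups of $\mathrm{PU}(2,1)$ by gluing triangles whose vertices are vectors in a hermitian space. The construction yields

- geometrically infinite groups without parabolic elements that uniformize disc bundles over closed orientable surfaces of every sufficiently large genus,
- convex cocompact groups $F\rtimes\mathbb Z$, where $F$ is a nonabelian free group of finite rank, and
- a finitely generated group that has nonempty domain of discontinuity and is not finitely presentable.

This solves a problem of Kapovich and disproves a conjecture stated by Apanasov. No computer calculations are used.

**Contents**

1. Introduction
2. General construction: 2.1. Preliminaries. Complexes of triangles; 2.2. Discreteness; 2.3. Heights and handles; 2.4. From handlebodies to disc bundles
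3. Explicit examples: 3.1. Three triangles; 3.2. Free groups and surface groups; 3.3. A fourth triangle
4. Appendix: opening the cusps: 4.1. Solving the relations; 4.2. Admissibility
5. References

## 1. Introduction

Can a complete complex hyperbolic manifold be topologically as simple as a disc bundle over a closed surface $\Sigma$ and yet be geometrically infinite? Every finitely generated Fuchsian group is geometrically finite. In real hyperbolic $3$-space there are degenerate surface groups [Ber], [Jør], and they are central to the theory of Kleinian groups. The complex hyperbolic plane contains no real hyperbolic $3$-space, and it has been unclear which of the two patterns it follows.

The complex hyperbolic disc bundles of [GKL], [AGG], [BGr], and [Bro] are convex cocompact. Closed surface groups with parabolic elements appear in [Rem], but they are still geometrically finite. According to the survey [Kap2], the only known finitely generated, geometrically infinite subgroups of $\mathrm{PU}(2,1)$ come from singular fibrations of ball quotients [Kap1]. They are not finitely presentable and their limit set is the whole sphere.

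Apanasov [Apa, Conjecture 4.12] stated the conjecture that a finitely generated discrete subgroup of $\mathrm{PU}(2,1)$ with nonempty domain of discontinuity is geometrically finite. Kapovich [Kap1, Section 6] asked this as well, and also asked whether such a group is finitely presentable. The existence of geometrically infinite surface groups is [Kap2, Problem 10.7]. We settle these questions.

**Theorem A.** *Let $\Sigma$ be a closed orientable surface of sufficiently large genus. Then there is a discrete and faithful representation $\pi_1\Sigma\to\mathrm{PU}(2,1)$ whose image is geometrically infinite and contains no parabolic elements. The quotient manifold is diffeomorphic to an open disc bundle over $\Sigma$ and its injectivity radius is bounded away from zero.*

**Theorem B.** *There is a convex cocompact subgroup $F\rtimes\mathbb Z\subset\mathrm{PU}(2,1)$, where $F$ is a nonabelian free group of finite rank. The group $F$ is purely loxodromic and geometrically infinite, and it has nonempty domain of discontinuity.*

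**Theorem C.** *There is a finitely generated discrete subgroup of $\mathrm{PU}(2,1)$ that has nonempty domain of discontinuity and is not finitely presentable.*

We do not estimate the genus in Theorem A, and we do not know whether these representations are limits of convex cocompact ones.

Several ingredients have antecedents. The fibre of a fibration over the circle is the classical degenerate group [Jør], and we detect fibres by combinatorial Morse theory in the manner of [BBr]. Our coordinates combine the Gram matrix invariants of [AGG], the lengths of [Pen], and the bending of ideal triangles of [Wil]. The opening of cusps is a form of Thurston's Dehn surgery; see [Sch] for $\mathrm{PU}(2,1)$ and [Wei] for a general theory. Subsection 2.4 is in the spirit of the combination and necklace constructions of [GLT], [GKL], and [DGu]. The analogue of Theorem C for real hyperbolic $4$-space is due to Kapovich and Potyagailo [KPo].

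**Outline of the construction.** We glue three real ideal triangles along three edges. Seen from a cusp, the neighbouring cusps form a subgraph of the Cayley graph of the integer Heisenberg group. Two isometric spheres centred at nonadjacent vertices of this graph can meet only behind a third one (Lemma 3.1.2). This local property is what gives discreteness and faithfulness.

The cusp groups are Klein bottle groups. We deform the isotropic vertices into positive vectors, so that the vertical translations become complex reflections of large order. The resulting group is convex cocompact.

Next, we assign heights to the edges so that each edge is the highest side of exactly one triangle and the lowest side of exactly one triangle. In the corresponding infinite cyclic cover, all $2$-handles cancel against $1$-handles and only finitely many $1$-handles survive. The cover is therefore a geometrically infinite handlebody.

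A $4$-dimensional handlebody is a disc bundle over a surface with boundary. We close this surface with $\mathbb R$-Fuchsian pieces attached near the ideal boundary. The degenerate ends are not touched.

## 2. General construction

In this section, we reduce Theorems A and B to finding a finite complex of triangles with a few local properties. Corners of manifolds are rounded without comment.

### 2.1. Preliminaries. Complexes of triangles

**2.1.1.** Let $V$ be a three-dimensional complex vector space with a hermitian form $\langle-,-\rangle$ of signature $++-$, linear in the first argument. The negative points of $\mathbb PV$ form the complex hyperbolic plane $\mathbb B$, the isotropic points form $\partial_\infty\mathbb B$, and $\overline{\mathbb B}:=\mathbb B\cup\partial_\infty\mathbb B$. We abbreviate $\mathrm{PU}(2,1)$ to $\mathrm{PU}$.

A discrete group $G\subset\mathrm{PU}$ with domain of discontinuity $\Omega\subset\partial_\infty\mathbb B$ is *convex cocompact* if $(\mathbb B\cup\Omega)/G$ is compact. A group without parabolic elements is geometrically finite exactly when it is convex cocompact, and then all closed geodesics of $\mathbb B/G$ lie in one compact set [Bow].

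A *manifold with ideal boundary* is a manifold with charts onto open subsets of $\overline{\mathbb B}$ and with transition maps in $\mathrm{PU}$. Balls of bounded radius in $\mathbb B$ whose centres tend to an ideal point shrink to this point. Hence:

**Remark 2.1.2.** *Let $W$ be a neighbourhood of a compact set $C$ in a manifold with ideal boundary. Then, for some $r>0$, every nonideal point of $C$ is the centre of a ball in $W$ isometric to a ball of radius $r$ in $\mathbb B$.* ∎

**2.1.3. Heisenberg coordinates.** Take $\langle x,y\rangle=2x_2\overline y_2-x_1\overline y_3-x_3\overline y_1$ and $\infty:=(1,0,0)$. The other points of $\overline{\mathbb B}$ are $(w,z,1)$ with $\operatorname{Re}w\ge|z|^2$. The ideal ones, $[z,t]:=(|z|^2+it,z,1)$, form the Heisenberg group
$$[a,s]\cdot[z,t]=[a+z,\ s+t+2\operatorname{Im}(\overline az)].$$
Its left translations and the rotations $[z,t]\mapsto[e^{i\alpha}z,t]$ are given by unitary matrices fixing the vector $\infty$.

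A curve is *horizontal* if $dt=2\operatorname{Im}(\overline z\,dz)$ along it. A *horizontal segment* is a horizontal lift of a straight segment in the $z$-plane. Isometries fixing the point $\infty$ send horizontal segments to horizontal segments.

**2.1.4. Triangles.** A *vertex* is a nonzero vector $v\in V$ considered up to a factor of modulus $1$. Its *norm* is $\langle v,v\rangle$. A *triangle* consists of linearly independent, pairwise nonorthogonal vertices $v_0,v_1,v_2$ such that any two of them span a subspace of signature $+-$ and
$$\operatorname{ang}(v_0,v_1,v_2):=\arg\big(-\langle v_0,v_2\rangle\langle v_2,v_1\rangle\langle v_1,v_0\rangle\big)\in(-\pi,\pi).$$
This *angular invariant* is alternating in the vertices. The *length* of a side is $\lambda_{ij}:=|\langle v_i,v_j\rangle|$. Two triangles with the same norms, lengths, and angular invariant differ by a unique element of $\mathrm{PU}$.

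Fix representatives with $\langle v_0,v_1\rangle=-\lambda_{01}$ and put $\varkappa:=\operatorname{ang}(v_0,v_1,v_2)$. There is a unique representative of $v_2$ such that
$$\langle v_2,v_0\rangle=-\lambda_{02}e^{-i\varkappa/2},\qquad\langle v_2,v_1\rangle=-\lambda_{12}e^{i\varkappa/2}.$$
Its component $\nu$ orthogonal to $v_0$ and $v_1$ is the *normal* of the triangle at the side $v_0v_1$. If another triangle with the same side has normal $\nu'$, the *dihedral angle* from the first triangle to the second is $\arg(\nu'/\nu)$. It does not change when $v_0$ and $v_1$ are interchanged. The second triangle is determined by its invariants and the dihedral angle, and it depends smoothly on them.

**2.1.5. Complexes.** Let $K_0$ be a connected complex obtained from finitely many abstract triangles by identifying sides. Vertices are identified only when this is forced, so their links are connected graphs. *Geometric data* on $K_0$ consist of norms of vertices, lengths of edges, and angular invariants, realizable by triangles in $V$, together with additive dihedral angles around each edge.

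Let $\Phi$ be the fundamental group of $K_0$ minus its vertices, and let $\widetilde K$ be the corresponding universal cover with the vertices put back. The stabilizer $\Phi_v$ of a vertex is the fundamental group of its link in $K_0$. Placing the triangles of $\widetilde K$ in $V$ one after another, we obtain a development of $\widetilde K$ and a holonomy $\varrho:\Phi\to\mathrm{PU}$.

Denote by $G$ and $K$ the quotients of $\Phi$ and $\widetilde K$ by the normal subgroup generated by all the groups $\Phi_v\cap\ker\varrho$. The holonomy and the development descend to $G$ and $K$. The complex $K$ is simply connected. The group $G$ acts freely on its edges and triangles, and $\varrho$ is injective on each vertex stabilizer $G_v$. We use the same letter for a vertex of $K$ and for its vector.

### 2.2. Discreteness

We prove a version of Poincaré's Polyhedron Theorem whose hypotheses concern one vertex of $K$ at a time.

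**2.2.1.** For a vertex $v$ and a vertex $u$ of its link, put
$$H(v,u):=\big\{x\in\overline{\mathbb B}:|\langle x,u\rangle|\le|\langle x,v\rangle|\big\},\qquad f_u(x):=\frac{\langle x,u\rangle}{\langle x,v\rangle},\qquad h(x):=-\frac{\langle x,x\rangle}{|\langle x,v\rangle|^2}.$$
No point of $\overline{\mathbb B}$ is orthogonal to both $u$ and $v$. Hence, the compact set $H(v,u)$ misses $\mathbb Pv^\perp$. Let $S(v,u)\subset\overline{\mathbb B}$ be given by $|f_u|=1$. For a triangle $vuu'$, put $S(v,u,u'):=S(v,u)\cap S(v,u')$.

**Definition 2.2.2.** The geometric data are *admissible* if the following hold for every vertex $v$.

**(a)** The vector $v$ is positive, and $\varrho G_v$ has a subgroup of finite index generated by a loxodromic isometry.

**(b)** The complex $K$ is simplicial and the link of $v$ has no cycles of length less than $6$. If $u,u'$ are distinct nonadjacent vertices of the link and $x\in H(v,u)\cap H(v,u')$, then they have a common neighbour $u''$ in the link with $|\langle x,u''\rangle|<|\langle x,v\rangle|$.

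**(c)** Each $S(v,u)$ is a smooth closed $3$-ball and each $S(v,u,u')$ is a smooth closed disc, both transversal to $\partial_\infty\mathbb B$. At every point of $S(v,u)$, the functions $h,|f_u|$ have positive derivatives along a common tangent vector. At every point of $S(v,u,u')$, the same holds for $h,|f_u|,|f_{u'}|$.

Assume the data admissible. The limit set $\Lambda_v$ of $\varrho G_v$ consists of two points of $\mathbb Pv^\perp$, and $G_v$ acts properly and cocompactly on $\overline{\mathbb B}\setminus\Lambda_v$. The sets $H(v,u)$ fall into finitely many orbits, so they form a locally finite family there. The *polyhedron* of $v$ is
$$P(v):=\big\{x\in\overline{\mathbb B}\setminus\Lambda_v:|\langle x,v\rangle|\le|\langle x,u\rangle|\text{ for all }u\text{ adjacent to }v\big\}.$$
For $x\in P(v)$, let $\sigma(x,v)$ consist of $v$ and of all its neighbours $u$ with $x\in S(v,u)$. By (b), these neighbours are pairwise adjacent in the link. Thus, $\sigma(x,v)$ is a vertex, an edge, or a triangle of $K$.

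**Lemma 2.2.3.** *For fixed $v$, the discs $S(v,u,u')$ are pairwise disjoint and lie in $P(v)$. Every face $P(v)\cap S(v,u)$ is a closed $3$-ball. The polyhedron $P(v)$ is diffeomorphic to $\overline{\mathbb B}\setminus\Lambda_v$.*

**Proof.** Suppose that $x\in S(v,u,u')$ lies in $H(v,u_1)$ for a third vertex $u_1$ of the link. One of $u,u'$, say $u$, is not adjacent to $u_1$. By (b), $u$ has a neighbour $u_2$ with $|f_{u_2}(x)|<1$. The vertices $u_2,u'$ are distinct and nonadjacent, so they have a common neighbour $u_3$ with $|f_{u_3}(x)|<1$. Then $u,u_2,u_3,u'$ is a cycle of length $4$, which is excluded. The first assertion follows.

If $x\in S(v,u)\setminus P(v)$, then, by (b), $|f_{u'}(x)|<1$ for some $u'$ adjacent to $u$ in the link. So the face is obtained from the $3$-ball $S(v,u)$ by cutting off caps along disjoint, properly embedded discs. It is therefore a $3$-ball.

The geodesic rays orthogonal to the complex geodesic $\mathbb Pv^\perp$ identify $\overline{\mathbb B}\setminus\mathbb Pv^\perp$ with $(\partial_\infty\mathbb B\setminus\mathbb Pv^\perp)\times[0,\infty)$, the second coordinate being $h$. Using (c) and a partition of unity, modify the vector field $\partial/\partial h$ near the faces, on a set compact modulo $G_v$. We obtain a $G_v$-invariant field $\xi$ with $\xi h=1$ that points strictly into $P(v)$ along all faces. Every trajectory of $\xi$ starts on $\partial_\infty\mathbb B$. It reaches $P(v)$, because $h$ is bounded on $\bigcup_uH(v,u)$, and never leaves it afterwards. Thus, $P(v)$ results from $\overline{\mathbb B}\setminus\Lambda_v$ by pushing a part of the boundary into a collar. ∎

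**Theorem 2.2.4.** *For admissible data, $\varrho:G\to\mathrm{PU}$ is discrete, faithful, and convex cocompact. The polyhedra $P(v)$ tessellate $\mathbb B\cup\Omega$, and $\Omega\ne\varnothing$.*

**Proof.** Let $x\in P(v)$ and $v\ne u\in\sigma(x,v)$. We claim that $x\in P(u)$. Otherwise, some vertex $u'$ in the link of $u$ satisfies $|\langle x,u'\rangle|<|\langle x,u\rangle|$. Since $x\in H(u,v)$, condition (b) allows us to take $u'$ adjacent to $v$. This contradicts $x\in P(v)$. Now $\sigma(x,v)\subset\sigma(x,u)$, and these simplices are equal by symmetry.

Let $E$ be the disjoint union of the polyhedra, with $x\in P(v)$ identified with $x\in P(u)$ whenever $u\in\sigma(x,v)$. In a small neighbourhood of $x$, the polyhedron $P(u)$, $u\in\sigma(x,v)$, is the set of those $y$ for which $|\langle y,-\rangle|$ attains its minimum over $\sigma(x,v)$ at $u$. Therefore, $E$ is Hausdorff and the natural map $E\to\overline{\mathbb B}$ is a local homeomorphism. So $E$ is a manifold with ideal boundary. Its interior is connected by Lemma 2.2.3.

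The polyhedra form a locally finite family in $E$ with finitely many $G$-orbits, and $G_v$ acts properly and cocompactly on $P(v)$. Hence, $G$ acts properly and cocompactly on $E$. By Remark 2.1.2, the interior of $E$ is complete. It is thus mapped isometrically onto $\mathbb B$, and $E$ is embedded in $\overline{\mathbb B}$.

An element of $\ker\varrho$ preserves every polyhedron. It therefore lies in $G_v$ and is trivial. Properness gives discreteness and $E\subset\mathbb B\cup\Omega$. As $E/G$ is compact and dense in $(\mathbb B\cup\Omega)/G$, we have $E=\mathbb B\cup\Omega$. Finally, $P(v)$ contains the ideal points of $\mathbb Pv^\perp\setminus\Lambda_v$. ∎

### 2.3. Heights and handles

Here, we give a combinatorial condition under which a finite cover of $\mathbb B/G$ has a handlebody as an infinite cyclic cover.

**Definition 2.3.1.** A *height function* on $K$ is an integer-valued function on the edges, equivariant with respect to a homomorphism $\varphi:G\to\operatorname{Isom}\mathbb Z$, such that

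- the sides of every triangle have three different heights,
- every edge is the highest side of exactly one triangle and the lowest side of exactly one triangle, and
- every group $\varphi G_v$ is infinite.

Let $G'\subset G$ have finite index and put $F:=G'\cap\ker\varphi$. Then $K/F$ has finitely many edges of each height. It has finitely many vertices, because infinite subgroups of $\operatorname{Isom}\mathbb Z$ have finite index.

**Lemma 2.3.2.** *There are a finite set $\mathcal E$ of edges of $K/F$, a numbering $s_1,s_2,\dots$ of the remaining edges, and a numbering $\Delta_1,\Delta_2,\dots$ of all triangles such that $s_i$ is a side of $\Delta_i$ and the other two sides belong to $\mathcal E\cup\{s_1,\dots,s_{i-1}\}$.*

**Proof.** Let $D$ bound the differences of heights within a triangle. Match a triangle with its highest side if all its sides have nonnegative height, and with its lowest side otherwise. Different triangles are matched with different edges. All edges of negative height and all edges of height at least $D$ are matched. Let $\mathcal E$ consist of the unmatched edges. List the matched edges by their heights, in the order $0,1,\dots,D,-1,D+1,-2,D+2,\dots$ ∎

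**Proposition 2.3.3.** *Suppose that the data are admissible and that $K$ has a height function. Then $G$ has a torsion-free subgroup $G'=F\rtimes\mathbb Z$ of finite index, where $F$ is a geometrically infinite nonabelian free group of finite rank.*

*Moreover, $\overline M:=(\mathbb B\cup\Omega)/F$ is obtained from a submanifold $M_0$ by attaching a locally finite sequence of cancelling pairs of $1$- and $2$-handles. Here, $M_0$ is a compact orientable $1$-handlebody $\widehat M_0$ minus finitely many boundary points.*

**Proof.** By Theorem 2.2.4 and Selberg's Lemma, there is a torsion-free subgroup $G'$ of finite index such that $\varphi G'$ is an infinite cyclic group of translations. Put $F:=G'\cap\ker\varphi$. Each $G'\cap G_v$ is infinite cyclic with infinite image under $\varphi$, so $F$ acts freely on the vertices of $K$.

Thus, $\overline M$ is glued from finitely many polyhedra. Their faces correspond to the edges of $K/F$, and the discs $S(v,u,u')$ correspond to the triangles. Three faces meet along each disc. Thicken the discs to $2$-handles, and then thicken what is left of the faces to $1$-handles. By Lemma 2.2.3, what is left of each polyhedron is a $4$-ball minus two boundary points. The $2$-handle of a triangle runs exactly once over the $1$-handle of each of its sides.

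Let $M_0$ consist of the punctured balls and of the $1$-handles of the edges in $\mathcal E$. By Lemma 2.3.2, the other handles can be attached in the order $s_1,\Delta_1,s_2,\Delta_2,\dots$, and the handles of $s_i$ and $\Delta_i$ cancel. In particular, $M_0$ is connected and $F=\pi_1\overline M=\pi_1M_0$ is free of finite rank.

The group $F$ is nontrivial because $K$ has infinitely many vertices. It is not cyclic because the convex cocompact group $G'$ contains no $\mathbb Z^2$. Being normal in $G'$, the group $F$ has the same domain of discontinuity $\Omega$. It has no parabolic elements, and $\overline M$ is noncompact, being an infinite cover. So $F$ is geometrically infinite. ∎

### 2.4. From handlebodies to disc bundles

We now turn $\overline M$ into a disc bundle by surgery near a link in its ideal boundary.

**Theorem 2.4.1.** *Under the hypotheses of Proposition 2.3.3, let $\Sigma$ be a closed orientable surface of sufficiently large genus. Then there is a complete complex hyperbolic manifold $N$, diffeomorphic to an open disc bundle over $\Sigma$, whose injectivity radius is bounded away from zero and whose closed geodesics do not all lie in one compact set.*

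**Proof.** Write $\widehat M_0=\Sigma_0\times\mathbf B^2$, where $\mathbf B^2$ is the closed disc and $\Sigma_0$ is a disc with holes. The components of the link $\gamma:=\partial\Sigma_0\times\{0\}$ are homotopically nontrivial. The handles outside $M_0$ meet $\partial M_0$ in a regular neighbourhood of a locally finite graph. By general position, we can isotope $\gamma$ off the punctures and off this neighbourhood. Then $\gamma\subset\Omega/F$, and $\gamma$ has a compact neighbourhood $W\subset M_0$ in $\overline M$ that is disjoint from all these handles. Everything below takes place inside $W$.

*Step 1. Making the link polygonal.* A lift of a component of $\gamma$ to $\Omega$ is invariant under a loxodromic isometry $g$. Choose Heisenberg coordinates in which $g$ fixes $\infty$. After a small isotopy of the component, we can assume that the lift is smooth and horizontal [Gei, Theorem 3.3.1].

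Divide the lift, $g$-invariantly, into short arcs. The projection to the $z$-plane of an arc of length $\ell$ encloses, together with its chord, a signed area $O(\ell^3)$. Replace this projection by the two equal sides of an isosceles triangle with the same chord and the same signed area. Their horizontal lift has the same ends as the arc, and their directions differ from those of the arc by $O(\ell)$. Hence, for a fine subdivision, we obtain an isotopic link made of horizontal segments. We again call it $\gamma$.

*Step 2. Doubling at the corners.* Translate a corner $o$ of $\gamma$ to $[0,0]$. Each of the two segments issuing from $o$ lies on the boundary of an $\mathbb R$-plane $\{w\in\mathbb R,\ z\in e^{i\alpha}\mathbb R\}$. For a small $\delta>0$, consider
$$H_o:=\{|w|<\delta\},\qquad R_o:(w,z,1)\mapsto(\delta^2/w,\ \delta z/w,\ 1).$$
The involution $R_o\in\mathrm{PU}$ interchanges the two sides of the bisector $|w|=\delta$. It acts on both $\mathbb R$-planes as the reflection in the geodesic $w=\delta$.

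Remove all the sets $H_o$ from $\overline M$, take two copies of the result, and glue them along the bisectors by the maps $R_o$. We get a manifold with ideal boundary. A side $oo'$ of $\gamma$ and its copy form a closed curve $\gamma'$. A lift of $\gamma'$ develops onto an open arc in the boundary of an $\mathbb R$-plane $\Pi$. The holonomy $R_oR_{o'}$ preserves $\Pi$ and acts on it as a hyperbolic translation whose axis joins the ends of this arc.

Topologically, $H_o$ is a half-ball that meets $\gamma$ in an unknotted arc. We can therefore identify $\widehat M_0\setminus\bigcup H_o$ with $\Sigma_0\times\mathbf B^2$ so that the bisectors become $I_o\times\mathbf B^2$, for disjoint arcs $I_o\subset\partial\Sigma_0$, and the rest of $\gamma$ stays in the zero section. The gluing maps are diffeomorphisms of $3$-balls fixing the points $\partial I_o\times\{0\}$. They are isotopic, relative to these points, to bundle maps. So $\widehat M_0$ turns into a disc bundle over the orientable surface $\Sigma_1$ obtained by doubling $\Sigma_0$ along the arcs $I_o$. The curves $\gamma'$ form the boundary of its zero section.

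*Step 3. Capping.* The orthogonal projection onto $\Pi$ extends continuously to $\overline{\mathbb B}$. It is a closed disc bundle over the open plane $\Pi$, and each ideal point of $\Pi$ is its own only preimage. The isometries of $\Pi$ extend to elements of $\mathrm{PU}$ commuting with the projection. In this way, every real hyperbolic surface has an associated $\mathbb R$-Fuchsian disc bundle.

Consider the funnel of $\Pi/\langle R_oR_{o'}\rangle$ that faces $\gamma'$, and let $l$ be the length of its closed geodesic. Let $U_r$ consist of $\gamma'$ and of the fibres over the points of the funnel at distance greater than $r$ from the geodesic. The sets $U_r$ are half-tubular neighbourhoods of $\gamma'$ that shrink to $\gamma'$ as $r\to\infty$. Fix $r$ so large that their closures, for all curves $\gamma'$, are disjointly embedded in the manifold of Step 2.

In the funnel, draw a closed equilateral geodesic polygon going once around, with $4m$ vertices equidistant from the closed geodesic and with angles $2\pi/4m$ on the side of this geodesic. In curvature $-1$, the distance $d$ from the polygon to the closed geodesic is given by the Lambert quadrilateral formula
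$$\sinh d\cdot\sinh\frac l{8m}=\cos\frac\pi{4m}.$$
Hence, $d>r$ for all large $m$. Take the annulus between the polygon and the curve at distance $r$, and pair the sides of the polygon according to a product of $m$ commutators. The result is a hyperbolic surface of genus $m$ with one boundary circle. Replace $U_r$ by the disc bundle associated with this surface. Doing so for all curves $\gamma'$, we obtain a connected manifold with ideal boundary $\overline N$. Let $N$ be its interior.

Removing the sets $U_r$ leaves a disc bundle over $\Sigma_1$, and the caps are attached along the solid tori over $\partial\Sigma_1$. A diffeomorphism of solid tori is isotopic to a map of disc bundles. Thus, $\widehat M_0$ turns into a compact disc bundle $\widehat N_0$ over a closed orientable surface $\Sigma$. The numbers $m$ can be chosen independently for different caps, so every sufficiently large genus occurs.

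*Step 4. The manifold $N$.* The manifold $\overline N$ is obtained from $\widehat N_0$ minus finitely many boundary points by attaching a locally finite sequence of cancelling pairs of handles. Let $N_i$ be the interior of the manifold obtained after $i$ pairs, so that $N=\bigcup N_i$. There are diffeomorphisms $N_i\to N_{i+1}$ that are the identity on any prescribed compact set. Choose these sets so large that they exhaust $N$ and their preimages in $N_0$ exhaust $N_0$. Then the compositions $N_0\to N_i$ stabilize on compact sets and define a diffeomorphism $N_0\to N$. So $N$ is an open disc bundle over $\Sigma$.

Outside a compact set, $\overline N$ consists of two copies of $\overline M\setminus W$. The injectivity radius of $\mathbb B/F$ is bounded away from zero, since this manifold covers a convex cocompact one. By Remark 2.1.2, there is a radius such that every point of $N$ is the centre of a standard ball of this radius. In particular, $N$ is complete.

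Finally, the images of a closed geodesic of $\mathbb B/F$ under the deck group $G'/F=\mathbb Z$ leave every compact subset of $\overline M$. All but finitely many of them survive in $N$, and they leave every compact subset of $N$. ∎

## 3. Explicit examples

In this section, we describe a complex with two vertices, three edges, and three triangles to which Section 2 applies. Adding one more triangle gives Theorem C.

### 3.1. Three triangles

We begin with data whose vertices are isotropic. They are governed by the following graph.

**3.1.1. The Heisenberg graph.** Let $L$ be the graph with the vertices
$$(X,Y,Z):=[X+iY,\ 2XY+4Z],\qquad X,Y,Z\in\mathbb Z,$$
whose edges are the horizontal segments of unit length in the directions $\pm1,\pm i$. Thus, the neighbours of $(X,Y,Z)$ are
$$(X,Y\pm1,Z),\qquad(X\pm1,Y,Z\mp Y).$$
Left translations by the vertices and the rotation by $\pi/2$ preserve $L$. The graph is bipartite, and going around a unit square changes $Z$ by $\pm1$. So $L$ has no cycles of length less than $6$.

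**Lemma 3.1.2.** *Let $u,u'$ be distinct nonadjacent vertices of $L$, and let $x=(w,z,1)\in\overline{\mathbb B}$ satisfy $|\langle x,u\rangle|\le1$ and $|\langle x,u'\rangle|\le1$. Then $u,u'$ have a common neighbour $u''$ with $|\langle x,u''\rangle|<1$.*

**Proof.** We can assume that $u=[0,0]$ and $u'=[a,t]$. Then $-\langle x,u\rangle=w$ and
$$-\langle x,u'\rangle=w':=w-2\overline az+|a|^2-it.$$
We have $\operatorname{Re}w\ge|z|^2$ and $\operatorname{Re}w'\ge|z-a|^2$, whence $|a|\le2$. Moreover,
$$|t|\le|\operatorname{Im}w|+|\operatorname{Im}w'|+2|z|\,|z-a|\le|\operatorname{Im}w|+\operatorname{Re}w+|\operatorname{Im}w'|+\operatorname{Re}w'\le2\sqrt2<4.$$
Since $u,u'$ are distinct and nonadjacent, either $|a|=2$ and $t=0$, or $|a|=\sqrt2$ and $t=\pm2$. In both cases, they have a common neighbour $u''$.

In the first case, $z=a/2$ and $w=1$. So $x=u''$ and $\langle x,u''\rangle=0$.

In the second case, change the coordinates so that $u''=[0,0]$ and $\{u,u'\}=\{[1,0],[i,0]\}$. The hypotheses become $|w+1-2z|\le1$ and $|w+1+2iz|\le1$. The identity
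$$(1+i)(w+1)=i(w+1-2z)+(w+1+2iz)$$
gives $|w+1|^2\le2$, that is, $|w|^2\le1-2\operatorname{Re}w$. If $\operatorname{Re}w>0$, we are done. If $\operatorname{Re}w=0$, then $z=0$ and $|w+1|\le1$, so $w=0$. ∎

**3.1.3. The complex.** Let $K_0$ have two vertices $A,B$ and three oriented edges
$$p:A\to B,\qquad q:B\to B,\qquad r:B\to A.$$
Attach two triangles $T_+,T_-$ along $pqr$ and one triangle $T_0$ along $pq^{-1}r$. We regard the indices $+,0,-$ as the numbers $1,0,-1$.

The symbol $s\xrightarrow{k}s'$ denotes the edge of a link that leads from an end of $s$ to an end of $s'$ through a corner of $T_k$. The link of $A$ has two vertices joined by three edges. The link of $B$ is a cycle of length four with two opposite edges doubled. Based at the ends of $p$, they contain the loops
$$a_\pm:\ p\xrightarrow{0}r\xrightarrow{\pm}p,\qquad\qquad b_{jk}:\ p\xrightarrow{0}q\xrightarrow{j}r\xrightarrow{0}q\xrightarrow{k}p\qquad(j,k=\pm).$$
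The group $\Phi_A$ is freely generated by $a_+,a_-$, and $\Phi_B$ is freely generated by $b_{++},b_{+-},b_{--}$. We denote loops and their holonomies by the same letters.

Our geometric data depend on seven real parameters:

- the norms of $A,B$ are $\varepsilon_A,\varepsilon_B$;
- the lengths of $p,q,r$ are $\lambda,1,\lambda^{-1}$;
- in $T_k$, we have $\operatorname{ang}(v,u,u')=k\kappa$ when the pair of sides $(vu,vu')$ is $(p,q)$, $(q,r)$, or $(r,p)$;
- the dihedral angle from $T_0$ to $T_k$ along the edge $s$ is $k\theta_s$.

The *base data* are
$$\varepsilon_A=\varepsilon_B=\kappa=0,\qquad\lambda=1,\qquad\theta_p=\theta_q=\frac\pi2,\qquad\theta_r=-\frac\pi2.$$
For them, every triangle has the Gram matrix with $0$ on the diagonal and $-1$ elsewhere. Its signature is $++-$, so all nearby parameters define geometric data.

**3.1.4. Walking in a link.** Let $\varepsilon_A=\varepsilon_B=0$ and place a vertex at $\infty$. A triangle with the vertices $\infty$, $\lambda_{01}[0,0]$, $\lambda_{02}[z,t]$ and angular invariant $\varkappa$ satisfies
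$$|z|^2+it=\frac{\lambda_{12}}{\lambda_{01}\lambda_{02}}e^{i\varkappa}.$$
Its normal at the first side is a positive multiple of $(0,ze^{-i\varkappa/2},0)$. Define the *direction* at $u$ of a triangle $(\infty,u,u')$ to be $\arg(z_{u'}-z_u)-\frac12\operatorname{ang}(\infty,u,u')$. The dihedral angles along the edge $\infty u$ are then the differences of directions.

Let $\alpha$ be the direction of $T_0$ at a vertex $u$ of the link. Make a step $s\xrightarrow{k}s'$ from $u$ to $u'$, and put $\varkappa:=\operatorname{ang}(\infty,u,u')$. Then
$$\arg(z_{u'}-z_u)=\alpha+k\theta_s+\frac\varkappa2,\qquad\alpha'=\alpha+\pi+k(\theta_s-\theta_{s'})+\varkappa,\tag{3.1.5}$$
where $\alpha'$ is the direction of $T_0$ at $u'$. If $\kappa=0$, the steps are horizontal segments.

We start each loop at $[0,0]$ with $\alpha=0$. Its holonomy is the rotation by the final value of $\alpha$, followed by the translation by the final point. For the base data, all steps are edges of $L$, and (3.1.5) gives the following table.

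| loop | steps in the $z$-plane | final point | final $\alpha$ |
|---|---|---|---|
| $a_\pm$ | $1,\ \pm i$ | $[1\pm i,\pm2]$ | $\pi$ |
| $b_{++}$ | $1,\ -i,\ -1,\ i$ | $[0,-4]$ | $\pi$ |
| $b_{+-}$ | $1,\ -i,\ -1,\ -i$ | $[-2i,-4]$ | $\pi$ |
| $b_{--}$ | $1,\ i,\ -1,\ -i$ | $[0,4]$ | $\pi$ |

If the final point is $[z,t]$ and the final $\alpha$ is $\pi$, the square of the holonomy is the translation by $[0,2t]$. Therefore,
$$a_+^2a_-^2=1,\qquad b_{++}b_{--}=1,\qquad b_{++}^2=b_{+-}^2.\tag{3.1.6}$$
These relations turn each of $\Phi_A,\Phi_B$ into the Klein bottle group $\Gamma:=\langle g,g'\mid g^2=g'^2\rangle$, with $(g,g')=(a_+,a_-^{-1})$ or $(b_{++},b_{+-})$, respectively. Put $c:=g^2$ and $d:=g^{-1}g'$. Every element of $\Gamma$ is uniquely of the form $d^kc^m$ or $d^kc^mg$, and $(d^kc^mg)^2=c^{2m+1}$.

**Lemma 3.1.7.** *For the base data, $G_A\simeq G_B\simeq\Gamma$, and the links of $A$ and $B$ in $K$ are embedded in $L$ as full subgraphs $L_A$ and $L_B$. A vertex of $L$ with two neighbours in $L_v$ belongs to $L_v$.*

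**Proof.** The element $d$ is a translation that moves $z$ by $\pm2i$, and $c$ is a nontrivial vertical translation. Hence, $\Gamma$ acts faithfully and freely on the vertices of $L$.

The vertices of the link of $A$ are the orbits of $(0,0,0)$ and $(1,0,0)$. Here $a_\pm$ sends $(X,Y)$ to $(1-X,\pm1-Y)$, and $c$ increases $Z$ by $1$. The two orbits are distinguished by the parity of $X+Y$, and their union is
$$L_A=\{X=0\}\cup\{X=1\}.$$

The vertices of the link of $B$ are the orbits of $(0,0,0)$, $(1,0,0)$, $(1,-1,0)$, and $(0,-1,-1)$. We have
$$b_{++}(X,Y,Z)=(-X,-Y,Z-1),\qquad b_{+-}(X,Y,Z)=(-X,-Y-2,Z-2X-1).$$
The four orbits are distinguished by the parities of $X$ and $Y$, and their union is
$$L_B=\{X=0\}\cup\{X=1,\ Z\text{ even}\}\cup\{X=-1,\ Z\text{ odd}\}.$$

By the list of neighbours in 3.1.1, every vertex of $L_v$ has exactly three neighbours in $L_v$, and every other vertex of $L$ has at most one. Since the links are trivalent, they are full subgraphs. ∎

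### 3.2. Free groups and surface groups

The base data satisfy condition (b) of Definition 2.2.2 by Lemmas 3.1.2 and 3.1.7. To meet condition (a), we deform them.

**Proposition 3.2.1** [Appendix, Propositions 4.1.2 and 4.2.2]. *For every sufficiently large $n$, there are admissible data on $K_0$ for which the relations (3.1.6) hold and both vertex groups are $\Gamma/\langle c^n\rangle$.*

**Lemma 3.2.2.** *For these data, $K$ has a height function.*

**Proof.** Attach a copy of $\mathbb Z$ to each edge and each triangle of $K_0$, and consider the numbers $\eta_{k,s}$:

| | $p$ | $q$ | $r$ |
|---|---|---|---|
| $T_+$ | $0$ | $2$ | $1$ |
| $T_-$ | $5$ | $4$ | $0$ |
| $T_0$ | $1$ | $0$ | $2$ |

Identify the copy of an edge $s$ with the copy of $T_k$ by $\tau\mapsto\eta_{k,s}+\tau$. There is one exception: for the side $p$ of $T_0$, use $\tau\mapsto\eta_{0,p}-\tau$. Over $\widetilde K$, all copies become identified with that of the base lift of $p$. Define the height of an edge as the position of the zero of its copy. This function is equivariant with respect to a homomorphism $\varphi:\Phi\to\operatorname{Isom}\mathbb Z$.

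The edge $p$ is the lowest side in $T_+$, the highest in $T_-$, and the middle one in $T_0$. The last fact is not affected by the exceptional reversal. Each of $q,r$ also takes the three positions once. So the first two conditions of Definition 2.3.1 hold.

The consecutive heights along our loops are
$$a_+:0,-1,0;\qquad a_-:0,-1,-6;$$
$$b_{++}:0,1,2,4,6;\qquad b_{+-}:0,1,2,4,3;\qquad b_{--}:0,1,5,7,6.$$
Each loop uses the exceptional identification once. Hence,
$$\varphi(a_\pm)\tau=-3\pm3-\tau,\qquad\varphi(b_{++})\tau=\varphi(b_{--})\tau=6-\tau,\qquad\varphi(b_{+-})\tau=3-\tau.\tag{3.2.3}$$
These reflections satisfy (3.1.6), and $\varphi(c)=1$. So $\varphi$ descends to $G$ and the heights descend to $K$. Each $\varphi G_v$ contains two different reflections and is therefore infinite. ∎

**Proof of Theorems A and B.** Take the data of Proposition 3.2.1 and the height function of Lemma 3.2.2. Theorem B follows from Theorem 2.2.4 and Proposition 2.3.3.

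The manifold $N$ of Theorem 2.4.1 is complete, so its holonomy $\pi_1\Sigma\to\mathrm{PU}$ is discrete and faithful. The bound on the injectivity radius excludes parabolic elements. The closed geodesics of $N$ do not lie in a compact set, so the group is geometrically infinite by 2.1.1. ∎

### 3.3. A fourth triangle

Return to the base data and add to $K_0$ a second copy $T_*$ of $T_0$, at dihedral angle $\pi$ from $T_0$ along all three edges. Denote by $\Phi^*,G^*,K^*$ the corresponding objects of 2.1.5.

**Lemma 3.3.1.** *The link of every vertex of $K^*$ is the whole graph $L$. The holonomy $G^*\to\mathrm{PU}$ is discrete and faithful, and its domain of discontinuity is nonempty.*

**Proof.** The new generators of the vertex groups are the bigons formed by corresponding corners of $T_0$ and $T_*$. Each develops to two consecutive steps in the same real direction. Up to inversion, their holonomies are $(X,Y,Z)\mapsto(X+2,Y,Z)$ and, for the second bigon at $B$, $(X,Y,Z)\mapsto(X+2,Y,Z+2)$.

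They preserve the parities that distinguish the orbits in Lemma 3.1.7. Every element of $G_A^*$ that is not a translation changes the parity of $X$. Every such element of $G_B^*$ changes the parity of $Z$. So both groups act freely on the vertices of $L$, and the links are embedded in $L$. Being $4$-valent, they coincide with $L$. By Lemma 3.1.2, $K^*$ satisfies condition (b).

The unit translations, the rotation by $\pi/2$, and the interchange of $x_1$ and $x_3$ belong to $\mathrm{GL}_3(\mathbb Z[i])$. These moves relate the coordinate systems attached to any two flags of $K^*$, so all vertices have representatives in $\mathbb Z[i]^3$. For a negative $x\in\mathbb Z[i]^3$, the function $v\mapsto|\langle x,v\rangle|^2$ thus takes positive integer values.

We claim that this function has at most one strict local minimum. Otherwise, join two such minima by an edge path with the least possible sum of values. The maximum on the path is attained at an interior vertex $v$. If its two neighbours on the path coincide or are adjacent, we can delete $v$. If not, (b) allows us to replace $v$ by a vertex with a smaller value. In both cases the sum decreases, a contradiction.

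Put a vertex $v$ at $\infty$. Let $U$ be the open set of points of $\overline{\mathbb B}\setminus\{\infty\}$ lying in none of the sets $H(v,u)$. It contains the ideal point $[0,2]$. If $\varrho(g)U$ meets $U$, the intersection contains a negative point with coordinates in $\mathbb Z[i]$, and the claim gives $gv=v$. Since $G_v^*$ acts faithfully and properly on $U$, the lemma follows. ∎

**Proof of Theorem C.** Folding $T_*$ onto $T_0$ defines a homomorphism $\Phi^*\to\Phi$. Pull back the heights and the homomorphism $\varphi$ of Lemma 3.2.2.

On the vertex groups, $\varphi$ coincides with the action of the holonomy on the coordinate $Y$, after the substitution $\tau=3Y-\frac32$ at $A$ and $\tau=\frac32Y+3$ at $B$. For the old generators, this follows from (3.2.3). The new ones act trivially on both $\tau$ and $Y$. Hence, $\varphi$ descends to $G^*$. Let $F^*\subset G^*$ be its kernel. By Lemma 3.3.1, $F^*$ is a discrete subgroup of $\mathrm{PU}$ with nonempty domain of discontinuity.

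The complex $K^*/F^*$ has finitely many vertices. Their stabilizers in $F^*$ are discrete groups of translations preserving $Y$, so they are finitely generated and abelian. The group $F^*$ is generated by these finitely many stabilizers and by one element for each edge of $K^*/F^*$. A triangle expresses the element of one side through those of the other two sides and the stabilizers. The proof of Lemma 2.3.2, applied to the lifts of $T_0,T_+,T_-$, shows that finitely many edges suffice. So $F^*$ is finitely generated.

Make the triangles of $K^*$ Euclidean and equilateral. The links have no cycles of length less than $6$ and $K^*$ is simply connected, so $K^*$ is $\mathrm{CAT}(0)$ and hence contractible [BHa, Chapter II.5]. As $F^*$ acts freely on edges and triangles, the spectral sequence of the action [Brn, Chapter VII.7] gives an exact sequence
$$H_2(F^*,\mathbb Z)\to H_2(K^*/F^*,\mathbb Z)\to\bigoplus_{v\in K^*/F^*}H_1(F^*_v,\mathbb Z).$$
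The last group is finitely generated. In $K^*/F^*$, each of the infinitely many lifts of $T_*$ has the same boundary as a lift of $T_0$, so the middle group has infinite rank. Thus, $H_2(F^*,\mathbb Z)$ has infinite rank, and $F^*$ is not finitely presentable. ∎

## 4. Appendix: opening the cusps

This section contains the proof of Proposition 3.2.1. All data are those of 3.1.3, with parameters close to the base ones.

### 4.1. Solving the relations

An antiholomorphic symmetry reduces the relations (3.1.6) to five real equations in five unknowns.

**4.1.1.** For $v\in\{A,B\}$, use the following basis of $V$, attached to the base lift of $p$. Let $e_1:=v$. Let $e_3$ be the multiple of the other end of $p$ with $\langle e_1,e_3\rangle=-1$. Let $e_2$ be the positive multiple of the normal of $T_0$ with $\langle e_2,e_2\rangle=2$. The Gram matrix of this basis is real. For $\varepsilon_A=\varepsilon_B=0$, we get the coordinates of 3.1.4.

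The holonomy of an element of $\Phi_v$ is represented by a unique unitary matrix $g$ with $ge_1=e_1$. It depends smoothly on the parameters. Complex conjugation fixes the base lift of $T_0$ and changes the signs of all angular invariants and dihedral angles. It therefore interchanges the roles of $T_+$ and $T_-$, which gives
$$a_-=\overline{a_+},\qquad b_{--}=\overline{b_{++}}.$$

Denote by $\hat g$ the lower right $2\times2$ block of $g$. It is the action of $g$ on $V/\mathbb Cv$, and it defines a Möbius transformation of $z=x_2/x_3$. If $\varepsilon_v\ne0$, then $V/\mathbb Cv\simeq v^\perp$ and $\hat g$ is unitary. Hence,
$$\operatorname{Tr}g:=\operatorname{tr}\hat g\big/\sqrt{\det\hat g}$$
is real, where we choose a local branch of the root. By continuity, it is real for $\varepsilon_v=0$ as well.

**Proposition 4.1.2.** *For every sufficiently large $n$, there are data with $\varepsilon_A,\varepsilon_B>0$, tending to the base data as $n\to\infty$, for which the relations (3.1.6) hold. The generators $g,g'$ of $\Gamma$ act on the complex geodesic $\mathbb Pv^\perp$ as half-turns, and $c$ acts on $v^\perp$ as the scalar $e^{\pm2\pi i/n}$.*

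**Proof.** Let $z_0$ be the fixed point of $\hat b_{++}$ close to $0$. Consider the equations
$$\operatorname{Tr}a_+=\operatorname{Tr}b_{++}=\operatorname{Tr}b_{+-}=0,\qquad\operatorname{Im}z_0=0,\qquad\operatorname{Im}\big(b_{+-}^2-b_{++}^2\big)_{13}=0,\tag{4.1.3}$$
where the subscript denotes a matrix entry. They hold for the base data. We show that their differentials with respect to $\kappa,\theta_p,\theta_q,\theta_r,\lambda$ are independent there. For this purpose, we can set $\varepsilon_A=\varepsilon_B=0$ and use 3.1.4.

If $g$ rotates the $z$-plane by $\alpha$, then $\operatorname{Tr}g=\pm2\cos\frac\alpha2$. By (3.1.5), the rotation angles of $a_+$ and $b_{+k}$ are
$$\theta_r-\theta_p+\kappa\qquad\text{and}\qquad(\theta_q-\theta_r+\kappa)+k(\theta_q-\theta_p-\kappa).$$
So the first three equations have independent differentials and cut out the plane
$$\kappa=0,\qquad\theta_p=\theta_q=\theta_r+\pi=:\theta.$$
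On this plane, the steps of $b_{+k}$ are the horizontal segments
$$\lambda^{-1},\qquad-\lambda e^{i\theta},\qquad-\lambda,\qquad\lambda^{-1}e^{ik\theta}.$$
Consequently, $\operatorname{Im}z_0=\frac12(\lambda^{-1}-\lambda)\sin\theta$, and the fourth equation cuts out the line $\lambda=1$ transversally. On this line, the final point of $b_{+k}$ has
$$t=-4\sin\theta+2\sin\big((1-k)\theta\big).$$
The translation by $[0,2t]$ has the entry $2it$ in position $13$. The fifth equation therefore reads $4\sin2\theta=0$, and $\theta=\pi/2$ is a simple root.

By the implicit function theorem, (4.1.3) has a solution depending smoothly on small $(\varepsilon_A,\varepsilon_B)$. Let $\varepsilon_v\ne0$ and let $g$ be one of $a_+,b_{++},b_{+-}$. It has trace zero on $v^\perp$, so $g^2$ acts there as the scalar $e^{i\psi}:=-\det\hat g$, with $\psi$ small. Thus,
$$g^2x=e^{i\psi}x+\frac{1-e^{i\psi}}{\varepsilon_v}\langle x,v\rangle v,\qquad\sin\psi=\varepsilon_v\operatorname{Im}(g^2)_{13}.\tag{4.1.4}$$

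We now verify (3.1.6). The first formula in (4.1.4) gives $a_-^2=\overline{a_+^2}=a_+^{-2}$. By the fifth equation, $b_{++}$ and $b_{+-}$ have the same $\psi$, so $b_{++}^2=b_{+-}^2$. By the fourth equation, $b_{++}$ has a real eigenvector in $v^\perp$. Its two eigenvalues on $v^\perp$ are distinct and of modulus $1$, so the other eigenvector is orthogonal to the first and can also be taken real. Thus, $b_{++}$ is diagonal in a real basis, with eigenvalues of modulus $1$. Hence, $b_{--}=\overline{b_{++}}=b_{++}^{-1}$.

Denote by $\psi_A,\psi_B$ the values of $\psi$ at the two vertices. By (4.1.4) and the table in 3.1.4, the map $(\varepsilon_A,\varepsilon_B)\mapsto(\psi_A,\psi_B)$ has the differential $\operatorname{diag}(4,-8)$ at the origin. For large $n$, we can therefore achieve $\psi_A=2\pi/n$ and $\psi_B=-2\pi/n$, and then $\varepsilon_A,\varepsilon_B>0$. ∎

### 4.2. Admissibility

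We work with the data of Proposition 4.1.2, in the basis of 4.1.1 at a vertex $v$. The hermitian form, each vertex of $L_v$, and the matrix of each element of $\Gamma$ depend on $n$ and converge to their base values. The main point is that no long words of $\Gamma$ return to a bounded set.

**Lemma 4.2.1.** *For large $n$, the isometry $d$ is loxodromic and $G_v=\Gamma/\langle c^n\rangle$. If the matrices $d^{k_n}c^{m_n}$, with $|m_n|\le n/2$, stay bounded along a sequence $n\to\infty$, then so do $k_n$ and $m_n$.*

**Proof.** We have $\det\hat g=\det\hat g'=-e^{i\psi}$, so $d$ has determinant $1$ on $v^\perp$. It is a product of two half-turns of $\mathbb Pv^\perp$. It is not scalar on $v^\perp$, because $\hat d$ tends to a nontrivial translation. So the centres of the half-turns are distinct, and $d$ has eigenvalues $e^{\pm l}$ on $v^\perp$, where $l>0$ and $l\to0$.

Thus, $d$ is loxodromic, and $\Gamma/\langle c\rangle$ acts faithfully on $\mathbb Pv^\perp$ as an infinite dihedral group. Since $c$ has order $n$ in $\mathrm{PU}$, we get $G_v=\Gamma/\langle c^n\rangle$.

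The matrices $Q:=\log d$ tend to a nilpotent matrix with nonzero square. Hence, $1,Q,Q^2$ stay linearly independent in the limit. As $Q^2/l^2$ is the orthogonal projection onto $v^\perp$,
$$d^kc^m=1+e^{im\psi}\,\frac{\sinh kl}l\,Q+\frac{e^{im\psi}\cosh kl-1}{l^2}\,Q^2.$$
The limit of $c$ is not the identity. Taking $k=0$ and $m=1$, we see that $\psi/l^2$ has a finite nonzero limit.

If $d^kc^m$ stays bounded, so do the coefficients above. The coefficient of $Q$ bounds $k$. Then the coefficient of $Q^2$ bounds $|e^{im\psi}-1|/l^2$. Since $|m\psi|\le\pi$, this bounds $|m\psi|/l^2$ and hence $m$. ∎

**Proposition 4.2.2.** *For large $n$, the data are admissible.*

**Proof.** Condition (a) follows from Lemma 4.2.1.

*Condition* (b). The link of $v$ is $L_v/\langle c^n\rangle$. It is bipartite, and for $n\ge2$ it has no cycles of length $2$ or $4$. It remains to show, for large $n$, that distinct vertices of the link have distinct vectors, so that $K$ is simplicial, and that the last assertion of (b) holds.

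Suppose that one of these fails for infinitely many $n$. Using the action of $G_v$ and passing to a subsequence, we can write the offending pair as $u,\gamma_nu'$, where $u,u'\in L_v$ are fixed and $\gamma_n=d^{k_n}c^{m_n}$ with $|m_n|\le n/2$. There is a point
$$x_n\in H(v,u)\cap H(v,\gamma_nu'),$$
which we choose to witness the failure in the second case. Put $y_n:=\gamma_n^{-1}x_n\in H(v,u')$ and normalize $\langle x_n,v\rangle=\langle y_n,v\rangle=-1$.

The limit points of $x_n$ and $y_n$ in $\mathbb PV$ lie in the sets $H(v,u)$ and $H(v,u')$ of the base data, which miss $\mathbb Pv^\perp$. So we can assume that the vectors $x_n,y_n$ converge. Each limit spans with $v$ a subspace of signature $+-$. The matrix $\gamma_n$ maps $v$ to $v$, $y_n$ to $x_n$, and a unit vector orthogonal to $v,y_n$ to a unit vector orthogonal to $v,x_n$. Along a subsequence, both triples converge to bases. Hence, $\gamma_n$ stays bounded.

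By Lemma 4.2.1, we can assume that $\gamma_n$ is a fixed element $\gamma\in\Gamma$. The vertices $u,\gamma u'$ of $L_v$ are distinct, so their vectors are distinct for large $n$. This excludes the first kind of failure.

For the second kind, $u$ and $\gamma u'$ are nonadjacent in $L_v$, and hence in $L$. Apply Lemma 3.1.2 to $x:=\lim x_n$. It provides a common neighbour $u''$ with $|\langle x,u''\rangle|<1$, and $u''\in L_v$ by Lemma 3.1.7. The strict inequality persists for $x_n$ when $n$ is large, a contradiction.

*Condition* (c). Up to the action of $G$, this condition concerns finitely many compact sets cut out transversally. It is open in the parameters, so it suffices to verify it for the base data, with $v=\infty$.

The set $S(v,u)$ is a translate of the bisector $\{|w|=1,\ \operatorname{Re}w\ge|z|^2\}$, a $3$-ball transversal to $\partial_\infty\mathbb B$. For a triangle $vuu'$, choose representatives whose pairwise products equal $-1$. Inverting their Gram matrix gives
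$$h=\tfrac12|1+f_u+f_{u'}|^2-1-|f_u|^2-|f_{u'}|^2.$$
In the affine coordinates $f_u,f_{u'}$, the set $S(v,u,u')$ is therefore the part of the torus $|f_u|=|f_{u'}|=1$ where $|1+f_u+f_{u'}|^2\ge6$. On the torus, this function has the critical values $0,1,9$ and a unique, nondegenerate maximum. So $S(v,u,u')$ is a disc transversal to $\partial_\infty\mathbb B$. On this disc, $|1+f_u|\ge\sqrt6-1>\sqrt2$. Hence, $\operatorname{Re}f_u>0$ there, and similarly $\operatorname{Re}f_{u'}>0$.

Finally, $h=2(\operatorname{Re}w-|z|^2)$ and, for $u=[a,t]$, we have $f_u=w-2\overline az+|a|^2-it$ with $\operatorname{Re}f_u\ge0$ on $\overline{\mathbb B}$. Keep $z$ fixed and move $w$ with velocity $1+f_u$ at a point of $S(v,u)$, or with velocity $1$ at a point of $S(v,u,u')$. All the required derivatives are positive. ∎
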